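\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{The minimal dilatation on the punctured torus\\ and the magic $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimal dilatation $\delta_{1,n}$ of pseudo-Anosov mapping classes on the torus with $n$ punctures for every $n\ge 300$.
It is the largest root of an explicit polynomial, and it is realized by a fibration of the Whitehead link exterior, which is a Dehn filling of the magic manifold.
In particular $n\log\delta_{1,n}$ converges to $1.6628\ldots$.
This answers a question of Kin, Kojima and Takasawa.
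\end{abstract}

\section{Introduction}

Let $\Sigma_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures.
A pseudo-Anosov mapping class of $\Sigma_{g,n}$ has a dilatation $\lambda>1$, whose logarithm is the least topological entropy in the class \cite{FLP}.
On a fixed surface only finitely many dilatations lie below any bound \cite{Ivanov}, so there is a least one, $\delta_{g,n}$.
We write $\delta(D_n)$ for the corresponding minimum on the $n$-punctured disk.

Computing these numbers is a long-standing problem.
Kin and Takasawa \cite{KT} showed that the small dilatation braids of Hironaka--Kin \cite{HK} and Venzke \cite{Venzke} all come from one hyperbolic $3$-manifold, the magic manifold.
They conjectured that this manifold produces the minimizers in genus $0$, and Tsang and Zeng \cite{TZ} confirmed this for all but six values of $n$.
In genus $1$, Tsai \cite{Tsai} proved that $\log\delta_{1,n}$ has order $1/n$.
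Kin, Kojima and Takasawa then asked for the torus analogue of McMullen's question \cite{McMullen} on closed surfaces.

\begin{prob}[{\cite[Question~1.2]{KKT}}]\label{prob}
Decide whether $\lim_{n\to\infty} n\log\delta_{1,n}$ exists, and find its value.
\end{prob}

\noindent
Using the Whitehead link, they proved
$$\limsup_{n\to\infty} n\log\delta_{1,n}\le 2\log\delta(D_4)=1.6628\ldots .$$
In the other direction, the theorem of Hironaka and Tsang \cite{HT} on fully punctured maps gives $n\log\delta_{1,n}\ge\log\frac{3+\sqrt5}{2}=0.9624\ldots$, which improves Penner's bound \cite{Penner}.

For coprime positive integers $p,q$, let $\lambda_{p,q}$ be the largest real root of
$$W_{p,q}(t)=t^{2p+2q}-t^{2p+q}-t^{p+2q}-t^p-t^q+1 .$$
Our main theorem gives the exact value of $\delta_{1,n}$ for all large $n$.

\begin{thm}\label{thm_main}
For each $n\ge300$, the minimal dilatation $\delta_{1,n}$ equals
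\begin{description}
\item[(1)] $\lambda_{k,\,k+1}$ if $n=2k+1$,
\item[(2)] $\lambda_{2k-1,\,2k+1}$ if $n=4k$,
\item[(3)] $\lambda_{2k-1,\,2k+3}$ if $n=4k+2$.
\end{description}
It is realized by the monodromy of a fibration on a Dehn filling of the magic manifold.
\end{thm}

\begin{cor}\label{cor_limit}
$\displaystyle\lim_{n\to\infty}n\log\delta_{1,n}=2\log\delta(D_4)$.
\end{cor}

The examples are those of \cite{KKT}; see also \cite{Pinsky}. What is new is the lower bound.
It follows from three estimates which hold for every $n$.

\begin{thm}\label{thm_bounds}
Let $f$ be a pseudo-Anosov homeomorphism of the torus with $n\ge1$ one-pronged singularities.
Let $\lambda$ be its dilatation and let $A\in SL(2,\Z)$ be its action on homology.
\begin{description}
\item[(1)] If $\operatorname{tr}A=2$ and $A\ne I$, then either $\lambda\ge\lambda_{p,q}$ for some coprime $p,q$ with $p+q\le n$, or $n\log\lambda>2.1$.
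\item[(2)] If $A=I$, then $n\log\lambda>1.7$.
\item[(3)] If $-2\le\operatorname{tr}A\le1$, then $\lambda^{-6}+\lambda^{-2n}\le1$.
\end{description}
\end{thm}

The minimizers have $n$ singularities away from the punctures.
Puncturing them doubles the Euler characteristic, and the estimate of \cite{HT} is then far from sharp.
We proceed differently.
We first show that there are short periodic orbits with extremal rotation vectors, by assigning to each point of such an orbit its own one-pronged singularity.
We then move the punctures onto two or three such orbits, lowering the dilatation until no further move is possible.
For the resulting map, a reciprocal polynomial with root $\lambda^{-1}$ has so few coefficients that they can be estimated by counting periodic orbits.

Several ingredients have precedents.
Puncturing a torus along orbits with different rotation vectors is due to Llibre--MacKay \cite{LM} and Doeff \cite{Doeff}.
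Descent to an orbit of least entropy is in the spirit of Boyland's work on monotone orbits \cite{Boyland}.
The polynomial is a form of the Teichm\"uller polynomial \cite{McMullen}, and its use together with the Lefschetz formula follows Lanneau--Thiffeault \cite{LT}.
Part (3) of Theorem~\ref{thm_bounds} is a standard short cycle estimate, compare \cite{Tsai,TZ}.

Section~\ref{sec_basic} collects the tools.
Theorems~\ref{thm_main} and~\ref{thm_bounds} are proved in Section~\ref{sec_tori}.
Section~\ref{sec_further} describes the minimizers and states what remains open.

\section{Notation and basic facts}\label{sec_basic}

\subsection{Pseudo-Anosov homeomorphisms of the torus}

Let $T=\R^2/\Z^2$.
A pseudo-Anosov homeomorphism $f:T\to T$ is allowed to have one-pronged singularities, which we call \emph{poles}.
Thus a pseudo-Anosov mapping class of $\Sigma_{1,n}$ is represented by such an $f$ with at most $n$ poles.
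We write $\lambda=\lambda(f)$ for its dilatation and $A=A(f)$ for its action on $H_1(T)$.
If $f$ has no pole, then $A$ is hyperbolic. Whenever $A$ is hyperbolic, $\lambda\ge\frac{3+\sqrt5}{2}$.

From now on $f$ has exactly $n\ge1$ poles.
If $k(y)$ denotes the number of prongs at $y$, the Euler--Poincar\'e formula reads
\begin{equation}\label{eq_EP}
n=\sum_{k(y)\ge3}\bigl(k(y)-2\bigr).
\end{equation}
We use the singular flat metric of $f$.
No leaf is closed or joins two singularities, and every half-leaf is dense \cite{FLP}.
A fixed point $y$ has index $1-k(y)$ if its prongs are fixed, and index $1$ otherwise.
So poles are the only fixed points of index $0$.

\begin{lem}\label{lem_markov}
The map $f$ has a Markov partition into at most $2n$ rectangles.
Their sides lie on singular leaves, and each pole lies in only one of them.
\end{lem}

\begin{proof}
We follow \cite[Section~3]{HT}.
From each pole draw a stable segment, all of the same generic length.
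From each of the other $s$ singularities draw all unstable prongs, up to their first intersection with these segments.
Then prolong each stable segment until it meets an unstable one.
The union of the stable segments is mapped into itself by $f$, and the union of the unstable segments by $f^{-1}$.

By (\ref{eq_EP}) we have $s\le n$, and we have drawn $2n+2s$ segments.
Each of them ends in two right-angled corners.
A complementary region is flat with geodesic sides, and it has a corner because no leaf is closed.
By Gauss--Bonnet it is a rectangle. Hence there are $n+s$ rectangles.
\end{proof}

Let $\mathcal G$ be the transition graph of this partition.
It is strongly connected and has spectral radius $\lambda$.

\subsection{Homology classes of periodic orbits}

Let $M$ be the mapping torus of $f:T\to T$.
We regard $\Gamma=\pi_1(M)$ as the group of all lifts to $\R^2$ of the powers of $f$, and we let $\tau:\Gamma\to\Z$ record the power.
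The stabilizer in $\Gamma$ of a lifted periodic point is infinite cyclic.
Its generator with $\tau>0$ is called the \emph{element} of the point, and $\tau$ of this element is the period.

Fix a lift $\widetilde R_i$ of each rectangle $R_i$.
Every path in $\mathcal G$ then has a \emph{label} in $\Gamma$, and labels multiply under concatenation.
An element $\gamma$ with $\tau(\gamma)>0$ labels a path from $R_i$ to $R_j$ exactly when $\gamma\widetilde R_i$ and $\widetilde R_j$ have a common interior point.
A closed path codes a periodic point, which is fixed by its label.
Every periodic orbit is coded by a closed path.

For the rest of Section~\ref{sec_basic} we assume that $A$ is unipotent.
Put $\Lambda=H_1(M;\Z)/\mathrm{torsion}$, and write $[\gamma]\in\Lambda$ for the class of $\gamma\in\Gamma$.
There are two cases.
\begin{itemize}
\item If $A=I$, then $\Gamma=\Lambda\cong\Z^3$.
\item Otherwise $A$ is conjugate to $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$, and we call $|k|\ge1$ the \emph{twisting number}.
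The center of $\Gamma$ is a cyclic group $\langle\phi\rangle$, and $\Lambda=\Gamma/\langle\phi\rangle\cong\Z^2$.
The commutator of $\alpha$ and $\beta$ is $\phi^{\pm k\det([\alpha],[\beta])}$.
So there are $|k|$ conjugacy classes of $\Gamma$ over each primitive class of $\Lambda$.
\end{itemize}
The \emph{class} of a periodic orbit $y$ is the class $[y]$ of its element.
Let $C=C(f)\subset\Lambda\otimes\R$ be the cone spanned by the classes of all periodic orbits.
It is spanned by the classes of the finitely many simple cycles of $\mathcal G$.
We write $\gamma\le\delta$ if $\delta-\gamma\in C$.
Let $e=e(f)$ be the sum of the classes of the orbits of poles, so that $\tau(e)=n$.

\subsection{The fibered face}

We use the following results of Thurston \cite{Thurston} and Fried \cite{Fried}, \cite[Expos\'e~14]{FLP}.

\begin{thm}\label{thm_TF}
Let $N\subset M$ be the complement of finitely many closed orbits of the suspension flow, including those of the poles.
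Let $\sigma\subset H^1(N;\R)$ be the open cone over the fibered face containing $\tau$.
For $a\in H^1(M;\Z)$ the following are equivalent:
$a$ is positive on $C\setminus\{0\}$;
$a$ is dual to a cross section of the flow;
$a\in\sigma$.
The closure of $\sigma$ is a maximal cone on which the Thurston norm is linear.
\end{thm}

If such an $a$ is primitive, the cross section is a torus and the return map $f_a$ is pseudo-Anosov.
It gives the same action of $\Gamma$ on the foliated plane, with $a$ in the role of $\tau$.
Applying (\ref{eq_EP}) to every $f_a$, we obtain a formula in which the sum runs over orbits:
\begin{equation}\label{eq_EP2}
e=\sum_{k(y)\ge3}\bigl(k(y)-2\bigr)[y].
\end{equation}

\begin{lem}\label{lem_polytope}
There is a polytope $Q\subset\Lambda\otimes\R$ with vertices in $\Lambda$ and nonempty interior such that $Q=e-Q$, the origin is a vertex of $Q$, and $Q$ spans the cone $C$.
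In particular $e$ is interior to $C$.
\end{lem}

\begin{proof}
Let $N$ be the complement of the orbits of poles. It is hyperbolic.
Restrict its Thurston norm to $H^1(M;\R)$.
This norm is integral on integral classes, so its dual unit ball $B$ is a symmetric polytope with vertices in $\Lambda$ \cite{Thurston}.

A norm minimizing surface dual to $b\in H^1(M;\Z)$ has $b(e)$ boundary components modulo $2$.
Hence $\|b\|\equiv b(e)\pmod 2$, and every vertex of $B$ is congruent to $e$ modulo $2\Lambda$.
A cross section dual to $b$ consists of tori with $b(e)$ punctures in all.
By Theorem~\ref{thm_TF}, it follows that $\|b\|=b(e)$ exactly when $b\ge0$ on $C$.
Now put $Q=\frac12(e-B)$.
\end{proof}

The next lemma allows us to change the set of punctures.
The isotopy from $f$ to $g$ identifies the groups $\Gamma$ and $\Lambda$ of the two maps.

\begin{lem}\label{lem_forget}
Let $X$ be a finite union of periodic orbits of $f$.
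Suppose that the class of $f$ relative to $X$ is pseudo-Anosov, with representative $g$.
Then $C(g)\subset C(f)$.
If all poles of $f$ lie in $X$, we may take $g=f$. Otherwise $\lambda(g)<\lambda(f)$.
\end{lem}

\begin{proof}
An integral class which is positive on $C(f)\setminus\{0\}$ is dual to a cross section, so it is a fibered class of the complement of the suspension of $X$.
These classes fill a convex cone containing $\tau$, and so they lie over one fibered face.
By Theorem~\ref{thm_TF} for $g$, they are positive on $C(g)\setminus\{0\}$. Thus $C(g)\subset C(f)$.

The map $f$ is $\lambda(f)^2$-quasiconformal for its flat structure.
If it has a pole outside $X$, then it is not a Teichm\"uller map of the marked torus $(T,X)$.
By Teichm\"uller's uniqueness theorem it is not extremal in its class.
So this class moves a point of the Teichm\"uller space of $(T,X)$ by less than $\log\lambda(f)$.
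Its minimal displacement is $\log\lambda(g)$; see \cite[Chapters~11 and~13]{FM}.
\end{proof}

\subsection{Existence of periodic orbits}

\begin{lem}\label{lem_fixed}
Let $\gamma\in\Gamma$ with $\tau(\gamma)>0$.
\begin{description}
\item[(1)] If a positive power of $\gamma$ fixes a point $y$, then $\gamma$ has a fixed point. If $y$ is not a pole, then $\gamma$ fixes a point which is not a pole.
\item[(2)] If $[\gamma]$ is interior to $C$, then $\gamma$ fixes a point which is not a pole.
\item[(3)] If $[\gamma]$ is primitive and $\gamma$ fixes a point which is not a pole, then at least two orbits, neither of them an orbit of poles, have elements conjugate to $\gamma$.
\end{description}
\end{lem}

\begin{proof}
(1) Suppose that $\gamma$ does not fix $y$.
Brouwer's lemma says that an orientation preserving homeomorphism of the plane with a non-fixed periodic point has a simple closed curve of index $1$ \cite{Brown}.
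Such a curve encloses a fixed point of nonzero index.

(2) The labels of the closed paths at $R_1$ form a semigroup whose directions are dense in $C$.
Choose in it $\alpha_1,\dots,\alpha_r$, where $r=\operatorname{rank}\Lambda$, whose classes are independent and have sum $d[\gamma]$ for some $d\ge1$.

If $A=I$, then $\alpha_1^N\alpha_2^N\alpha_3^N=\gamma^{dN}$.
If $A\ne I$, then $\alpha_1^N\alpha_2^N=\gamma^{dN}\phi^{j}$ and $\alpha_2^N\alpha_1^N=\gamma^{dN}\phi^{j'}$, where $j=cN^2+O(N)$, $j'=-cN^2+O(N)$ and $c\ne0$.
For large $N$, a product of positive powers of these two elements is therefore a power of $\gamma$.

In both cases a power of $\gamma$ labels a closed path which repeats the path $\alpha_1$ at least $N$ times in a row.
Since $[\alpha_1]$ is not parallel to $[\gamma]$, for large $N$ this path does not code a pole. Now apply (1).

(3) The map $f^{\tau(\gamma)}$ is homotopic to an affine map without fixed points, so each of its Nielsen classes has index $0$.
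As $[\gamma]$ is primitive, $\gamma$ is the element of every point that it fixes.
Hence the indices of the orbits with element conjugate to $\gamma$ add up to $0$.
\end{proof}

\subsection{A reciprocal polynomial}

Suppose that every singularity of $f$ has one or three prongs.
For $\gamma\in\Lambda$ let $\nu_\gamma$ be the number of periodic orbits of class $\gamma$, with one modification.
A three-pronged orbit $y$ is counted three times if the return map fixes its prongs, and otherwise it is counted once in the class $3[y]$.
Writing $\Lambda$ multiplicatively, we define the formal series
$$\Theta=\prod_{\gamma}(1-\gamma)^{\nu_\gamma}.$$

\begin{lem}\label{lem_theta}
\begin{description}
\item[(1)] The coefficients of $\Theta$ at $\gamma$ and at $2e-\gamma$ are equal. So $\Theta$ is a polynomial supported in $C\cap(2e-C)$.
\item[(2)] Substitute $t^{\tau(\gamma)}$ for $\gamma$. Then $\Theta$ vanishes at $t=\lambda^{-1}$. For $0<t<\lambda^{-1}$, the product $\Theta$ and all its subproducts converge to positive numbers.
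\item[(3)] If $A=I$, the sum of the coefficients of $\Theta$ is divisible by $4$.
\end{description}
\end{lem}

\begin{proof}
Let $\pi:\widehat T\to T$ be the double cover which orients the foliations, and let $\iota$ be its involution.
It is branched over the $2n$ singularities, so the $(-1)$-eigenspace $H$ of $\iota$ in $H_1(\widehat T;\R)$ has dimension $2n$.
Let $\hat f$ be the lift of $f$ which preserves the orientations of the foliations.
It acts symplectically on $H$, with spectral radius $\lambda$, and $\lambda$ is an eigenvalue.

In terms of Lefschetz numbers, the trace of $\hat f^j$ on $H$ is $\frac12\bigl(L(\iota\hat f^j)-L(\hat f^j)\bigr)$.
A regular fixed point of $f^j$ contributes $1$ to this number, and so does a fixed pole.
A three-pronged fixed point contributes $3$ if its prongs are fixed, and $0$ otherwise.
Hence the substitution in (2) turns $\Theta$ into $\det(1-t\hat f|_H)$.
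This proves (2), and it shows that the result is a palindromic polynomial of degree $2\tau(e)$.

The same holds for every $f_a$.
Given $\gamma$, choose a primitive $a$ close in direction to $\tau$ and so generic that no other point of $C\cap\Lambda$ has the same value as $\gamma$ or as $2e-\gamma$.
Then (1) follows from the statement for $f_a$.

For (3), let $H^+\subset H_1(\widehat T;\Z)$ be the sublattice fixed by $\iota$, and put $H^-=H_1(\widehat T;\Z)/H^+$.
The sum of the coefficients is $\det(1-\hat f|_{H^-})$.
The map $\pi_*$ is onto because $\pi$ is branched.
For $c\in H^+$ and any $c'$, the intersection number $\pi_*c\cdot\pi_*c'=c\cdot(c'+\iota c')=2\,c\cdot c'$ is even.
So $\pi_*$ induces a surjection $H^-\to H_1(T;\Z/2)$.
As $A=I$, it factors through the cokernel of $1-\hat f$.
This cokernel is therefore infinite or of order divisible by $4$.
\end{proof}

\section{Punctured tori}\label{sec_tori}

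\subsection{Fibers of genus $1$ in the magic manifold}

We recall some computations from \cite[Section~3]{KT}.
Let $(x,y,z)$ be a primitive second homology class of the magic manifold with $x,y>0$ and $x,y>z$.
It is represented by a fiber of Euler characteristic $-(x+y-z)$.
On the three cusps this fiber has $\gcd(x,y+z)$, $\gcd(y,z+x)$ and $\gcd(z,x+y)$ boundary components, and these carry $x$, $y$ and $x+y-2z$ prongs in total, respectively.
The dilatation of the monodromy is the largest root of
$$t^{x+y-z}-t^x-t^y-t^{x-z}-t^{y-z}+1.$$

Take $(x,y,z)=(p,q,-p-q)$ with $p,q$ coprime.
The fiber has genus $1$, with $p+q$ one-pronged and $p+q$ three-pronged boundary components, and the polynomial is $W_{p,q}$.
Filling the third cusp gives the Whitehead link exterior \cite{KKT}, and it shows that
\begin{equation}\label{eq_upper}
\delta_{1,\,p+q}\le\lambda_{p,q}.
\end{equation}

The number $\log\lambda_{p,q}$ is the unique positive zero of the increasing function
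\begin{equation}\label{eq_F}
h\longmapsto\cosh(p+q)h-\cosh ph-\cosh qh .
\end{equation}
For fixed $p+q$, it increases with $|p-q|$.
Let $h_n$ be its minimum over coprime pairs with $p+q=n$.
This is the logarithm of the number in Theorem~\ref{thm_main}.
Put $H_0=2\log\lambda_{1,1}=1.6628\ldots$.
Since $W_{1,1}=t^4-2t^3-2t+1$, we have $H_0=2\log\delta(D_4)$; see \cite{KKT}.

\begin{lem}\label{lem_numerics}
We have $h_n\ge H_0/n$ for $n\ge2$, and $h_n<H_0/(n-1)<1.67/n$ for $n\ge300$.
\end{lem}

\begin{proof}
Put $\rho(s)=\cosh s/(2\cosh\frac s2)$.
Then $\rho$ is increasing, $\rho(H_0)=1$, and $(\log\rho)'(s)\ge\frac12\tanh s>0.46$ for $s\ge H_0$.
The function (\ref{eq_F}) has the sign of $\rho(nh)-\cosh\frac{(p-q)h}2$.
This gives the first inequality.

For the second, take $h=H_0/(n-1)$, so that $nh=H_0+h$.
The optimal pair has $|p-q|\le4$, and $\log\rho(nh)>0.46h>2h^2\ge\log\cosh2h$.
\end{proof}

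\subsection{Extremal orbits are short}

Let $A$ be unipotent.
Let $b:\Lambda\to\Z$ be a surjection which is nonnegative on $C$ and vanishes on some nonzero vector of $C$.
The kernel $K$ of $b$ in $\Gamma$ is isomorphic to $\Z^2$.

Let $\mathcal G_b\subset\mathcal G$ be the union of the closed paths on whose labels $b$ vanishes.
Then $b$ vanishes on every closed path $c$ in $\mathcal G_b$.
Indeed, complete each edge of $c$ to a closed path with $b=0$. The complementary paths join up to a closed path with value $-b(c)$, and this value is nonnegative.

Let $Y$ be a strongly connected component of $\mathcal G_b$.
Choose the base point of $Y$ and conjugate all labels by paths in $Y$ starting there.
Then the edges of $Y$ have labels in the abelian group $K$.
So the closed paths in $Y$ span a cone $C_Y\subset K\otimes\R$, and each boundary ray of $C_Y$ contains the label of a simple cycle.
Let $e_Y\le e$ be the sum of the classes of those orbits of poles which either have $b>0$ or are coded by a cycle in $Y$.

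\begin{prop}\label{prop_short}
Suppose that a cycle of $Y$ on a boundary ray of $C_Y$ codes a regular orbit.
Let $z\in K$ be the primitive element on this ray. Then $[z]\le e_Y$.
\end{prop}

\begin{proof}
Take the base point of $Y$ on the cycle.
Let $x_0\in\R^2$ be the point coded by the cycle and let $s$ be its element, a power of $z$.
For $x$ in $O=\Gamma x_0$, let $U_x$ and $V_x$ be the unstable and stable leaves through $x$ in $\R^2$.

\medskip\noindent
\emph{Step 1: an order on $O$.}
Choose $b':K\to\Z$ with kernel $\langle z\rangle$ which is nonnegative on $C_Y$.
Let $\Gamma_+$ be the semigroup of all $\gamma$ such that $b(\gamma)>0$, or $b(\gamma)=0$ and $b'(\gamma)\ge0$.
Write $\gamma x_0\preceq\delta x_0$ if $\gamma^{-1}\delta\in\Gamma_+$.
This is a $\Gamma$-invariant total preorder on $O$, and its equivalence classes correspond to $\Gamma/\langle z\rangle$.
We claim that
\begin{equation}\label{eq_order}
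U_x\cap V_{x'}\ne\emptyset\quad\Longrightarrow\quad x'\preceq x .
\end{equation}
We may assume that $x=x_0$ and $x'=\gamma^{-1}x_0$.
For large $N$, the element $s^N\gamma s^N$ takes a point near $x_0$ to a point near $x_0$.
So it labels a closed path at the base point, and $b(\gamma)\ge0$.
If $b(\gamma)=0$, this path lies in $Y$, and $b'(\gamma)\ge0$.
Hence $\gamma\in\Gamma_+$, as claimed.

The order and (\ref{eq_order}) depend only on the action of $\Gamma$ on the foliated plane.
Let $a$ be any primitive class which is positive on $C\setminus\{0\}$.
It suffices to prove $a(z)\le a(e_Y)$.
In Steps 2 and 3 we work with $f_a$, whose deck group is $\ker a$.

\medskip\noindent
\emph{Step 2: disjoint regions.}
Let $\eta$ be the linear function on $\R^2$ which agrees with $b$ on the deck group.
It is not zero. We call it the height.
The difference $\eta(\gamma x_0)-b(\gamma)$ is bounded, since $O$ is finite modulo the deck group.

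Each half of $U_x$ is unbounded below.
Indeed, it is dense in the torus, so it crosses the stable leaf of a lifted periodic point with $b>0$.
It is invariant under the square of the element of $x$.
Under the positive powers of this element, the crossing point stays within bounded distance of the images of the periodic point, and the heights of these images tend to $-\infty$.
In the same way, each half of $V_x$ is unbounded above.
The argument also applies to the two prongs of a pole with $b=0$.

Tile $\R^2$ by the lifts of the rectangles of Lemma~\ref{lem_markov} for $f_a$.
A regular leaf which meets a tile crosses it.
So if $U_x$ and $V_{x'}$ meet the same tile, they intersect.
Let $E_x$ be the union of the tiles meeting $V_{x'}$ for some $x'\succeq x$, and define $E'_x$ likewise with $x'\succ x$.
Then $V_x$ lies in the interior of $E_x$, and $U_x$ misses $E'_x$ by (\ref{eq_order}).

Every tile meets some $U_y$ and some $V_{y'}$, with $y,y'\in O$ at uniformly bounded distance from it.
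Hence $E'_x$ contains an upper half-plane $\{\eta>c\}$ and, by (\ref{eq_order}), $E_x$ misses a lower half-plane.
Both sets are connected, because every $V_{x'}$ reaches the upper half-plane.

Let $D_x\subset D'_x$ be the components of $\R^2\setminus E_x$ and $\R^2\setminus E'_x$ which contain the lower half-plane, and put
$$Z_x=D'_x\setminus\overline{D_x}.$$
If $x\prec y$, then $E_y\subset E'_x$, and so $D'_x\subset D_y$.
Thus $Z_x$ and $Z_y$ are disjoint unless $x$ and $y$ are equivalent.
Note also that $U_x\subset D'_x$ and that $V_x$ misses $\overline{D_x}$.

\medskip\noindent
\emph{Step 3: each region contains a pole.}
Follow $U_x$ from $x$ in both directions until it meets $\overline{D_x}$, and call this arc $U$.
Follow $V_x$ in both directions until it leaves $D'_x$, and call this arc $V$.
The interiors of $U$ and $V$ lie in $Z_x$.
Close up $U$ by a path whose interior lies in $D_x$, and close up $V$ by a path in $E'_x$.
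The two loops meet only where the interiors of $U$ and $V$ cross.
Two loops in the plane cross an even number of times, so $U$ and $V$ cross at a second point besides $x$.

Hence there is a disk $B$ bounded by a subarc of $U$ and a subarc of $V$.
The sets $\overline{D_x}$ and $\R^2\setminus D'_x$ are connected and unbounded, and they miss $\partial B$.
So $B\subset Z_x$.
The boundary of $B$ is geodesic, except for two corners of angle $\pi/2$ or $3\pi/2$.
By Gauss--Bonnet, $B$ contains a pole $y$.

Suppose that $b$ vanishes on the class of $y$.
Then both prongs of $y$ are unbounded, so they leave $B$.
The unstable prong crosses $V_x$, and the stable prong crosses $U_x$.
It follows that a closed path of $\mathcal G$ runs along the cycles of both $x$ and $y$, and that its label is conjugate to a product of powers of their elements.
This path has $b=0$, so the cycle of $y$ lies in $Y$.
Thus in every case the orbit of $y$ is counted in $e_Y$.

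The deck group acts freely on $\Gamma/\langle z\rangle$ with $a(z)$ orbits, and it permutes the regions $Z_x$ accordingly.
We have therefore found $a(z)$ distinct poles of $f_a$ on the torus, all counted in $e_Y$.
So $a(z)\le a(e_Y)$.
\end{proof}

\subsection{Moving the punctures}

\begin{lem}\label{lem_descent}
Let $A$ be unipotent, with twisting number $k$ if $A\ne I$, and put $r=\operatorname{rank}\Lambda$.
Let $x_1,\dots,x_r$ be periodic orbits with independent classes $u_1,\dots,u_r$.
Let $\Lambda'$ be the lattice spanned by these classes, let $m$ be its index in $\Lambda$, and let $d$ be the greatest common divisor of the periods.
Then there is a pseudo-Anosov homeomorphism $g$ of a torus with the following properties.
\begin{description}
\item[(1)] Its lattice is $\Lambda'$, its periods are given by $\tau/d$, and $C(g)\subset C(f)$. If $r=3$, then $A(g)=I$. If $r=2$, then $A(g)$ is unipotent with twisting number $km$.
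\item[(2)] It has orbits of classes $u_1,\dots,u_r$ whose union contains all its poles. If one of these is an orbit of poles, it is the only orbit in its class.
\item[(3)] Either $\lambda(g)<\lambda(f)^d$, or else $m=1$, $g=f$ and the orbits in (2) are $x_1,\dots,x_r$.
\end{description}
\end{lem}

\begin{proof}
The preimage of $\Lambda'$ in $\Gamma$ defines an $m$-fold cover of $M$.
This cover is the mapping torus of a lift $f'$ of $f^d$ to a torus.
The map $f'$ satisfies (1), and $\lambda(f')=\lambda(f)^d$.
Each $x_i$ lifts to $m$ orbits of class $u_i$.
Choose one lift for each $i$ and let $X$ be their union.
If $X$ contains all poles of $f'$, then $m=1$.

Since $u_1,\dots,u_r$ is a basis of $\Lambda'$, the class of $f'$ relative to $X$ is pseudo-Anosov.
Indeed, if it were periodic, the $u_i$ would be parallel.
A reducing curve which is essential in the torus would suspend to a nonseparating torus missing $X$, and a nonzero cohomology class would then vanish on all $u_i$.
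A reducing curve bounding a disk would suspend to the boundary of a solid torus around which the orbits of $X$ wind at least twice in total.
Then some $u_i$ would not be primitive, or two of them would be parallel.

Let $g$ be the representative given by Lemma~\ref{lem_forget}.
Suppose that $g$ has an orbit of poles and another orbit in the same class.
Replace the first by the second in $X$, and pass to the new pseudo-Anosov representative.
By Lemma~\ref{lem_forget}, the cone does not grow and the dilatation drops strictly.
The number of points of $X$ stays the same, so this can happen only finitely many times.
The last map has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_bounds}(1)}\label{subsec_twist}

Here $C$ is a two-dimensional cone.
We first show that each boundary ray contains the class of an orbit $x$ with $[x]\le e$.
Take $b$ vanishing on the ray, any component $Y$ of $\mathcal G_b$, and a cycle on a boundary ray of $C_Y$.
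If this cycle codes a singular orbit, that orbit will do, by the definition of $e$ or by (\ref{eq_EP2}).
Otherwise $[z]\le e$ by Proposition~\ref{prop_short}, and $z$ has a fixed point by Lemma~\ref{lem_fixed}(1).

Let $u$ and $v$ be the classes obtained in this way on the two rays, and let $p$ and $q$ be the periods.
Since $u\le e$ and $v\le e$, both coordinates of $e$ in the basis $u,v$ are at least $1$.
Hence $p+q\le n$.

Apply Lemma~\ref{lem_descent} to these two orbits.
Let $g$ be the resulting map and let $\kappa=km$ be its twisting number.
The class $e(g)$ is interior to $C(g)$, which is the cone spanned by $u$ and $v$.
So both $u$ and $v$ are classes of poles, $e(g)=u+v$, and no other orbit has class $u$ or $v$.
By (\ref{eq_EP2}), the remaining singularities form a single three-pronged orbit of class $u+v$.

Now consider the polynomial $\Theta$ of $g$.
By Lemma~\ref{lem_theta}(1) it has degree $2$ in each of $u$ and $v$, and it is determined by its terms of total degree at most $2$:
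$$\Theta=1-u-v-c\,uv-c'(u^2+v^2)-u^2v-uv^2+u^2v^2,$$
where $c=\nu_{u+v}-1$ and $c'=\nu_{2u}\ge0$.
There are $\kappa$ conjugacy classes over $u+v$.
By Lemma~\ref{lem_fixed}(2) and (3), each of them contains at least two orbits.
All but one of these orbits are regular, so $c\ge2\kappa-2$.

Put $h=\frac1d\log\lambda(g)\le\log\lambda(f)$.
Then $\Theta$ vanishes at $u=\exp(-ph)$, $v=\exp(-qh)$.
Dividing by $2uv$, we get
$$\cosh(p+q)h\ge\cosh ph+\cosh qh+\kappa-1 .$$
If $\kappa=1$, then $m=1$, the periods $p$ and $q$ are coprime, and $h\ge\log\lambda_{p,q}$ by (\ref{eq_F}).
If $\kappa\ge2$, then $y=\cosh\frac{(p+q)h}2$ satisfies $2y^2-1\ge2y+1$.
So $y\ge\frac{1+\sqrt5}2$ and $(p+q)h>2.1$. \qed

\subsection{Proof of Theorem~\ref{thm_bounds}(2)}

Suppose that $A=I$ and $n\log\lambda\le1.7$.
Among such maps choose $f$ with $n$ least, and then with $\lambda$ least.

\medskip\noindent
\emph{Step 1: three orbits.}
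By Lemma~\ref{lem_fixed}(1), the primitive vector on each extremal ray of $C$ is the class of an orbit.
By Lemma~\ref{lem_polytope} it lies in $Q$.
We call a triple $(u,w,v)$ of such vectors \emph{admissible} if they lie on three consecutive extremal rays, with $w$ in the middle, and
\begin{equation}\label{eq_adm}
\tau(u)+\tau(w)\le n,\qquad\tau(u)+\tau(v)\le n .
\end{equation}

Admissible triples exist.
To see this, let $u'$ be a nonzero vertex of $Q$ with $\tau$ least. It is adjacent to $0$.
If $y$ is any vertex adjacent to $0$, then $e-y$ is a nonzero vertex, so $\tau(y)\le n-\tau(u')$.
Take the primitive vectors on the ray of $u'$ and on the next two rays.

We use coordinates $(r_1,r_2,r_3)=r_1u+r_2v+r_3w$.
Then $r_1,r_2\ge0$ on $C$.
The face $r_2=0$ of $C$ is spanned by $u$ and $w$, and the face $r_1=0$ by $v$ and $w$.

Call an admissible triple \emph{exceptional} if it is a basis of $\Lambda$ and the poles of $f$ form exactly two orbits, of classes $u$ and $v$.
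We may assume that our triple is not exceptional.
Indeed, in the exceptional case $e=(1,1,0)$, and every primitive extremal vector $z$ satisfies $z\le e$.
So $z$ is $u$, $v$, $w$, or a vector $(1,1,-j)$, and at most one vector of the last kind is extremal.
One does occur, with $j\ge1$, because $e-w=(1,1,-1)$ lies in $C$.
Thus the extremal rays are $u,w,v,z$ in cyclic order, with $\tau(w)+\tau(z)\le n$ and $\tau(u)+\tau(v)=n$.
Take the shorter of $w,z$, then the shorter of $u,v$, and then the other one of $w,z$.
This triple is admissible and not exceptional.

\medskip\noindent
\emph{Step 2: the map $g$.}
Apply Lemma~\ref{lem_descent} to orbits of classes $u,v,w$, and let $g$ be the result.
Since $e(g)$ is interior to $C(g)\subset C(f)$, both $u$ and $v$ are classes of poles of $g$.

Suppose that $w$ is not.
Then $g$ has at most $n/d$ poles by (\ref{eq_adm}), and $\log\lambda(g)\le1.7d/n$.
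By the choice of $f$ we get $d=1$ and $\lambda(g)=\lambda(f)$.
Lemma~\ref{lem_descent}(3) now says that the triple is exceptional, a contradiction.

So $e(g)=(1,1,1)$.
From now on all notation refers to $g$, except that $n$ and $\tau$ keep their meaning.
By Lemma~\ref{lem_descent}(2) and Lemma~\ref{lem_fixed}(1), the three orbits of poles are the only orbits on the rays of $u$, $v$ and $w$.

In (\ref{eq_EP2}), every singular orbit therefore has $r_1+r_2\ge1$.
Two orbits of classes $(1,0,j)$ and $(0,1,1-j)$ would need both $j\ge1$ and $1-j\ge1$.
Hence the remaining singularities form a single three-pronged orbit of class $(1,1,1)$, and Lemma~\ref{lem_theta} applies.
In particular $\Theta$ has degree at most $2$ in each of $u$ and $v$, and
\begin{equation}\label{eq_sym}
\Theta(u,v,w)=u^2v^2w^2\,\Theta(u^{-1},v^{-1},w^{-1}).
\end{equation}

\medskip\noindent
\emph{Step 3: the two faces through $w$.}
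Call a face of $C$ \emph{empty} if no orbit has its class in the relative interior of the face.
Call it \emph{full} if $\nu_\gamma\ge2$ for every primitive $\gamma$ in the relative interior.
We claim that each of the faces $r_2=0$ and $r_1=0$ is empty or full.
The argument is the same for both, so take $b=r_2$.

If the face is not empty, some $C_Y$ meets its relative interior.
If $C_Y$ is the whole face, then every interior class has a multiple which labels a closed path in $Y$.
In this case the face is full by Lemma~\ref{lem_fixed}(1) and (3).

Otherwise $C_Y$ has a boundary ray with primitive vector $z=(i,0,j)$, where $i,j\ge1$.
The orbits on this ray are regular, and $Y$ misses the cycle of $w$ or the cycle of $u$.
By Proposition~\ref{prop_short}, one of the vectors
$$u+v-z=(1-i,1,-j),\qquad v+w-z=(-i,1,1-j)$$
lies in $C$.
Both are excluded by the description of $C$ in Step 1. The claim follows.

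\medskip\noindent
\emph{Step 4: the face $r_2=0$ is empty.}
We evaluate the variables at $u=t^{\tau(u)}$, $v=t^{\tau(v)}$, $w=t^{\tau(w)}$.
Put $t_0=\exp(-1.7/n)$.
Since $t_0^{\,d}\le\lambda(g)^{-1}$, Lemma~\ref{lem_theta}(2) shows that $\Theta$ and $\Theta_0=\Theta|_{v=0}$ are nonnegative for $0<t\le t_0$.

The coefficients of $u^2v^0$ and $u^0v^2$ in $\Theta$ contain only positive powers of $w$, because the rays of $u$ and $v$ contain no orbits other than the poles.
They are exchanged by (\ref{eq_sym}), so both are constant multiples of $w$.
Expanding the product, we find
$$\Theta_0=(1-u)(1-w)-u(1-w)\sum_{j\ge1}\nu_{(1,0,j)}w^j-\bigl(\nu_{(2,0,1)}-\nu_{(1,0,1)}\bigr)u^2w .$$
Suppose that the face is full, and put $\nu=\nu_{(1,0,1)}\ge2$. Then
$$\Theta_0\le(1-u)(1-w)-2uw-(\nu-2)\,uw\,(1-u-w).$$
The right side is negative when $u+w=1$. Hence $u+w<1$ at $t_0$.
There $\sqrt{uw}\ge\exp(-0.85)>\sqrt2-1$ by (\ref{eq_adm}), and so
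$$\Theta_0\le(1-\sqrt{uw})^2-2uw<0 .$$
This is a contradiction. Thus the face is empty, and $\Theta_0=(1-u)(1-w)$.

\medskip\noindent
\emph{Step 5: the final estimate.}
The polynomial $P=(1-u)(1-v)(1-w)(1-uvw)$ satisfies (\ref{eq_sym}), and it agrees with $\Theta$ at $v=0$.
So it also has the same coefficient of $v^2$, and
$$\Theta=P-vG,\qquad G=G_0(w)+uG_1(w)+u^2G_2(w),$$
where $G(u,w)=u^2w^2G(u^{-1},w^{-1})$.
Put $S_i=G_0+\dots+G_i$, so that
$$G=(1-u)S_0+u(1-u)S_1+u^2S_2 .$$
Comparing the coefficients of $v$ in $\Theta/\Theta_0$ gives
$$\sum_{i,j}\nu_{(i,1,j)}u^iw^j=1+uw+\frac{G}{(1-u)(1-w)} .$$
The coefficients of $u^0$, $u^1$ and $u^2$ in this identity are
\begin{gather*}
\frac{S_0}{1-w}=\sum_{j\ge1}\nu_{(0,1,j)}w^j,\qquad
\frac{S_1}{1-w}=\sum_j\nu_{(1,1,j)}w^j-w,\\
\frac{S_2}{1-w}=\sum_j\nu_{(2,1,j)}w^j .
\end{gather*}
Let $0<w<1$.
By Lemma~\ref{lem_fixed}(3), the class $(1,1,1)$ contains a regular orbit besides the singular one. So $S_1\ge0$.

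Next put $\mu=S_2(1)=-\Theta(1,1,1)$.
The number $\nu_{(2,1,j)}$ is the sum of the coefficients of $S_2$ up to $w^j$, and $S_2(w)=w^2S_2(w^{-1})$.
Therefore
$$\nu_{(2,1,j)}+\nu_{(2,1,1-j)}=\mu\quad\text{for all }j .$$
Since $w^{1-j}\ge w^j$ for $j\ge1$, it follows that $S_2\ge\mu w$.
The class $(2,1,1)$ is interior to $C$, so $\mu>0$ by Lemma~\ref{lem_fixed}(2).
By Lemma~\ref{lem_theta}(3), $\mu\ge4$.

If the face $r_1=0$ is empty, then $G_0=0$, hence $G_2=0$, and $G=uS_2\ge4uw$.
If it is full, then $S_0\ge2w$, and
$$G\ge\bigl(2-2u+4u^2\bigr)w\ge(4\sqrt2-2)\,uw .$$
In both cases $G>3.65\,uw$.

Finally put $\xi=\tau(u)/n\in(0,1)$. By (\ref{eq_adm}), at $t=t_0$ we have
$$\frac{P}{uvw}\le\psi(\xi)=16\,\sinh(0.85\xi)\,\sinh^2\bigl(0.85(1-\xi)\bigr)\,\sinh\bigl(0.85(2-\xi)\bigr).$$
The function $\log\psi$ is concave, $\psi(\frac14)<3.342$, and $0<(\log\psi)'(\frac14)<0.101$.
So $\psi<3.342\exp(0.076)<3.61$ on $(0,1)$.
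Hence $\Theta<0$ at $t_0$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm_bounds}(3)}

The Lefschetz number $2-\operatorname{tr}A$ is not zero, so $f$ has a fixed point.
For some $j\le6$ the matrix $A^j$ is unipotent, and then $f^j$ has Lefschetz number $0$.
So not every fixed point of $f^j$ has index $1$, and $f^j$ fixes some point together with its prongs.
This gives a closed path of length $j$ in $\mathcal G$, and hence a simple cycle of length at most $6$.

The graph $\mathcal G$ is strongly connected, and it is not a single cycle because $\lambda>1$.
So a second simple cycle passes through a vertex of the first.
Its length is at most $2n$ by Lemma~\ref{lem_markov}.
Different words in these two cycles give different closed paths at that vertex.
Therefore $\lambda^{-6}+\lambda^{-2n}\le1$. \qed

\subsection{Proof of Theorem~\ref{thm_main}}

Let $n\ge300$. By (\ref{eq_upper}), $\log\delta_{1,n}\le h_n$.
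Let $f$ represent a pseudo-Anosov class of $\Sigma_{1,n}$ with $\log\lambda\le h_n$.
It has at most $n$ poles, and $n\log\lambda<1.67$ by Lemma~\ref{lem_numerics}.
In particular $A$ is not hyperbolic, and $f$ has a pole.

Theorem~\ref{thm_bounds}(2) excludes $A=I$.
Theorem~\ref{thm_bounds}(3) excludes $-2\le\operatorname{tr}A\le1$, because
$$\lambda^{-6}+\lambda^{-2n}>1-\frac{10.02}{n}+\exp(-3.34)>1-0.0334+0.0354>1 .$$
So Theorem~\ref{thm_bounds}(1) applies, and $\lambda\ge\lambda_{p,q}$ for some coprime $p,q$ with $p+q\le n$.
If $p+q<n$, then $\log\lambda\ge H_0/(n-1)>h_n$ by Lemma~\ref{lem_numerics}, which is false.
Hence $p+q=n$ and $\log\lambda=h_n$.
This proves the theorem.
Corollary~\ref{cor_limit} follows from Lemma~\ref{lem_numerics}. \qed

\section{Further discussion}\label{sec_further}

\subsection{The minimizers}

The proof also determines the singularities of every minimizer.

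\begin{cor}
Let $n\ge300$ and write $\delta_{1,n}=\lambda_{p,q}$ as in Theorem~\ref{thm_main}.
Let $f$ be a pseudo-Anosov homeomorphism of $\Sigma_{1,n}$ with this dilatation.
Then $f$ becomes isotopic to a single Dehn twist, or to its inverse, when the punctures are filled in.
All punctures are poles, and they form two orbits, of periods $p$ and $q$.
The other singularities form one orbit of $n$ three-pronged points.
\end{cor}

\begin{proof}
By the proof of Theorem~\ref{thm_main}, we are in the situation of Section~\ref{subsec_twist}, with $\kappa=1$, with the stated periods, and with $\lambda(g)=\lambda(f)$.
So $g=f$ by Lemma~\ref{lem_descent}(3), and the singularities of $g$ were found in Section~\ref{subsec_twist}.
\end{proof}

\subsection{Open cases}

We have not determined $\delta_{1,n}$ for $n<300$.
The size of this threshold comes from Theorem~\ref{thm_bounds}(3), which we have not tried to optimize.

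\begin{prob}
Is $\log\delta_{1,n}=h_n$ for every $n\ge2$?
\end{prob}

We also do not settle McMullen's question on the limit of $g\log\delta_{g,0}$.
Our argument forgets poles, and it applies Brouwer's lemma to a planar cover with nilpotent symmetry group.
Neither step is available on a closed surface of higher genus.

\begin{thebibliography}{99}

\bibitem{Boyland} P.~Boyland, \emph{Rotation sets and monotone periodic orbits for annulus homeomorphisms}, Comment. Math. Helv. 67 (1992).

\bibitem{Brown} M.~Brown, \emph{A new proof of Brouwer's lemma on translation arcs}, Houston J. Math. 10 (1984).

\bibitem{Doeff} H.~E.~Doeff, \emph{Rotation measures for homeomorphisms of the torus homotopic to a Dehn twist}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

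\bibitem{Fried} D.~Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem{HK} E.~Hironaka and E.~Kin, \emph{A family of pseudo-Anosov braids with small dilatation}, Algebr. Geom. Topol. 6 (2006).

\bibitem{HT} E.~Hironaka and C.~C.~Tsang, \emph{Standardly embedded train tracks and pseudo-Anosov maps with minimum expansion factor}, Groups Geom. Dyn. 19; arXiv:2210.13418.

\bibitem{Ivanov} N.~V.~Ivanov, \emph{Coefficients of expansion of pseudo-Anosov homeomorphisms}, Zap. Nauchn. Sem. LOMI 167 (1988).

\bibitem{KKT} E.~Kin, S.~Kojima and M.~Takasawa, \emph{Minimal dilatations of pseudo-Anosovs generated by the magic $3$-manifold and their asymptotic behavior}, Algebr. Geom. Topol. 13 (2013); arXiv:1104.3939.

\bibitem{KT} E.~Kin and M.~Takasawa, \emph{Pseudo-Anosov braids with small entropy and the magic $3$-manifold}, Comm. Anal. Geom. 19 (2011); arXiv:0812.4589.

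\bibitem{LT} E.~Lanneau and J.-L.~Thiffeault, \emph{On the minimum dilatation of pseudo-Anosov homeomorphisms on surfaces of small genus}, Ann. Inst. Fourier 61 (2011).

\bibitem{LM} J.~Llibre and R.~S.~MacKay, \emph{Rotation vectors and entropy for homeomorphisms of the torus isotopic to the identity}, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem{McMullen} C.~T.~McMullen, \emph{Polynomial invariants for fibered $3$-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{Penner} R.~C.~Penner, \emph{Bounds on least dilatations}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem{Pinsky} T.~Pinsky, \emph{The Farey tree and fibrations of the Whitehead link complement}, arXiv:2607.25194.

\bibitem{Thurston} W.~P.~Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no.~339.

\bibitem{Tsai} C.-Y.~Tsai, \emph{The asymptotic behavior of least pseudo-Anosov dilatations}, Geom. Topol. 13 (2009).

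\bibitem{TZ} C.~C.~Tsang and X.~Zeng, \emph{Minimum dilatations of pseudo-Anosov braids}, arXiv:2412.01648.

\bibitem{Venzke} R.~Venzke, \emph{Braid forcing, hyperbolic geometry, and pseudo-Anosov sequences of low entropy}, Ph.D. thesis, California Institute of Technology, 2008.

\end{thebibliography}

\end{document}
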